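\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem{defi}{Definition}

\title{\bf Stochastic spikes and the Batchelor limit\\ of passive scalar turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Kraichnan's passive scalar when the roughness exponent $\xi$ of the velocity approaches the smooth value $2$. Perturbation theory is singular there, and the leading behavior of the flatness anomaly $2\zeta_2-\zeta_4$ has been undecided since the 1990s. We prove that it is exactly of order $2-\xi$ in every dimension $d\ge2$. More generally, the ratios $\zeta_p/\zeta_2$, $p>2$, do not return to their normal values $p/2$. We also locate the scale at which Gaussian statistics break down, and compute the first correction to the flatness above that scale.

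The proof has two parts. The angle between two pairs of fluid particles is shown to spike in the manner described by Bauer and Bernard for strongly monitored quantum systems. An entropy inequality then carries the effect of these spikes from one window of scales to all the others.

We end with a conjecture on the limiting ratios.
\end{abstract}

\section{Introduction}
\label{sec:intro}

We consider a scalar field $\theta$ on $\mathbb R^d$, $d\ge2$, carried by a velocity $v$ and fed by a source $f$,
\begin{equation}
\partial_t\theta+v\cdot\nabla\theta=f,
\end{equation}
in its stationary state and at vanishing molecular diffusivity. Following Kraichnan \cite{K68}, $v$ and $f$ are independent centered Gaussian fields, white in time. The velocity is isotropic and divergence free, with spectrum proportional to $(m^2+|k|^2)^{-(d+\xi)/2}$, where $0<\xi<2$ and $0<m\le1$. The spatial covariance $\chi$ of the source is radial, $C^2$ and supported in the unit ball, with $\chi(0)=1$. If $d=2$ we also require $\int\chi=0$, so that the stationary variance is finite.

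Put $\gamma:=2-\xi$, and $S_p(r):=\E|\theta(x)-\theta(x')|^p$ for $|x-x'|=r$. We write $\zeta_p$ for any limit point of $\log S_p(r)/\log r$ as $r\to0$; our bounds hold for all of them. It is classical that $\zeta_2=\gamma$. Normal scaling would mean $\zeta_p/\zeta_2=p/2$.

Our subject is the Batchelor limit $\gamma\to0$. All the exponents vanish in this limit, so the question concerns their ratios. In a smooth flow the scalar increments are Gaussian to leading order. This suggests that $\zeta_4/\zeta_2\to2$, with an anomaly $2\zeta_2-\zeta_4$ of order $\gamma^{3/2}$ or $\gamma^2$. We show that this is false.

Here is the reason, in heuristic form. Measure the separation $R$ of a pair of particles by $y=|R|^\gamma$, which grows like the time $t$ in suitable units. Take two pairs that share a particle and whose values of $y$ differ by $\delta\ll t$. They feel the same strain, up to a perturbation of relative variance $\eta\asymp\delta/t$. The angle $\phi$ between them approximately solves
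\begin{equation}\label{eq:angle}
d\phi=\frac{\lambda^2}{2}(d-2)\,\eta\cot\phi\,dt+\lambda\sqrt{\sin^2\phi+\eta}\;dB_t,\qquad \lambda^2=\frac{4}{(d-1)\gamma t}.
\end{equation}
This is the situation analyzed by Bauer and Bernard \cite{BB}: the noise is strong, it drives the process to a fixed point, and a small perturbation releases it. The angle is almost always close to $0$ or $\pi$, and it leaves these values in brief spikes. By the rule found in \cite{BB}, the spike rate is $\lambda^2$ divided by the mass of the invariant measure, which gives $\lambda^2\sqrt\eta$. Each spike changes $\delta$ by about $\gamma t$. While $t$ doubles, $\delta$ therefore acquires a variance $\gamma t^2\sqrt{\delta/t}$. This is comparable to $\delta^2$ when $\delta\asymp\gamma^{2/3}t$. So each doubling of $r^\gamma$ produces fluctuations of order one, however small $\gamma$ is.

Let $T_*:=\min(1,\gamma m^{-\gamma})$. In the self-similar limit $m\to0$ we have $T_*=1$. Our main result is:

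\begin{prop}\label{prop:main}
There are $\alpha=\alpha(d)>0$ and $\gamma_0=\gamma_0(d,\chi)>0$ such that, for $\gamma\le\gamma_0$, $p>2$ and $r^\gamma\le\gamma^{2/3}T_*$,
\[
\frac{S_p(r)}{S_2(r)^{p/2}}\ \ge\ c_p\Big(\frac{\gamma^{2/3}T_*}{r^\gamma}\Big)^{\alpha(p/2-1)},
\]
where $c_p>0$ does not depend on $\gamma$, $m$ or $r$.
\end{prop}

\begin{cor}\label{cor:main}
For $\gamma\le\gamma_0$ and $p>2$ we have $1\le\zeta_p/\zeta_2\le\frac p2-\alpha(\frac p2-1)$. In particular
\[
\alpha\,(2-\xi)\ \le\ 2\zeta_2-\zeta_4\ \le\ 2-\xi .
\]
\end{cor}

The threshold $r^\gamma\asymp\gamma^{2/3}$ is sharp, and the approach to it is explicit. Set
\begin{equation}\label{eq:kappa}
J_d:=\int_0^\pi\sin^{d-2}\phi\,d\phi,\qquad \kappa_d:=\frac{4\pi}{(d-1)J_d}\sqrt{\frac{d+1}{2d}},
\end{equation}
so that $\kappa_2=2\sqrt3$ and $\kappa_3=\pi\sqrt{2/3}$.

\begin{prop}\label{prop:cross}
Assume $T_*=1$. When $r^\gamma\to0$ and $\gamma^{2/3}/r^\gamma\to0$, uniformly in $m$,
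\[
\frac{S_4(r)}{3S_2(r)^2}-1\ \sim\ \frac{4-\sqrt2}{6}\,\kappa_d\,\gamma\,r^{-3\gamma/2}.
\]
\end{prop}

Section \ref{sec:motiv} reviews earlier work and Section \ref{sec:pair} sets up the model. Section \ref{sec:spike} gives a version of the spike rule with explicit errors, which we apply to four particles in Section \ref{sec:four}. The results above are proved in Section \ref{sec:scalar}. We do not prove that $\zeta_p/\zeta_2$ converges as $\gamma\to0$; this is left as a conjecture in Section \ref{sec:disc}.

\section{Motivation from turbulence}
\label{sec:motiv}

The Kraichnan model is the standard testing ground for theories of anomalous scaling; see the review \cite{FGV}. Three expansions of its exponents were proposed in 1995: in small $\xi$ \cite{GK}, in $1/d$ \cite{CFKL}, and around the Batchelor limit \cite{SS}. The first two give a formula for the leading anomaly.

The third is singular, because a smooth flow keeps nearby collinear points collinear. Shraiman and Siggia found a boundary layer of width $\sqrt\gamma$ around these configurations, whose role was also noticed in \cite{BCKL}. For three points the layer was analyzed by matched asymptotics in \cite{PSS,BFL}. Equation (\ref{eq:angle}) is a dynamical version of this layer. Its width $\sqrt\eta$ depends on the configuration, and is of order $\gamma^{1/3}$ for the configurations that matter here.

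For the flatness we know of no accepted calculation of the leading term, even a formal one. Kraichnan's closure \cite{K94} gives $2\zeta_2-\zeta_4\sim2\gamma^2/d$. Frisch, Mazzino and Vergassola \cite{FMV} fitted their simulations by $a\gamma+b\gamma^{3/2}$, with $a$ much smaller than $b$. The simulations of \cite{CLMV} indicate instead that the exponents saturate at low order when $\gamma$ is small. Recent numerical work is in \cite{LCT}.

On the rigorous side, Le Jan and Raimond constructed the model at zero diffusivity \cite{LR02,LR04}. Hakulinen bounded its stationary correlations \cite{H}, and sharp second order results are proved in \cite{DGP}. These works do not address the anomaly as $\gamma\to0$.

From \cite{BB} we take the idea of running a spiking process on the clock of its quadratic variation, and of comparing that clock with physical time through the scale function and the invariant measure. That paper mentions turbulence as a speculative application, but considers no fluid model. Two other borrowed ideas appear in Section \ref{sec:entropy}. One is the expression of dissipation as a variance over particle paths \cite{BGK,DE}. The other is the use of $\E[N\log N]$ to measure the concentration of a positive martingale, as in the theory of cascades \cite{KP}.

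\section{One pair of particles}
\label{sec:pair}

From now on $\gamma$ is small. The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $d$, on $\chi$ when the source is involved, and on displayed indices. We write $O(\gamma^\infty)$ for a quantity that is $O(\gamma^k)$ for every $k$, and $\|\cdot\|_k$ for the $L^k$ norm of a random variable.

\subsection{The particles}

The spatial covariance of the velocity is
\[
\mathcal C(x)=c_\gamma\int\frac{e^{ik\cdot x}\,(I-\hat k\otimes\hat k)}{(m^2+|k|^2)^{(d+\xi)/2}}\,dk .
\]
Put $D:=\mathcal C(0)-\mathcal C$, and $a(r):=\hat x\cdot D(x)\hat x$ for $|x|=r$. Changing $c_\gamma$ only multiplies $\theta$ by a constant, in law. We choose it so that the limit of $D$ as $m\to0$ is
\[
D_0(x)=\frac{|x|^{\xi}}{\gamma d}\Big[\Big(1+\frac{\xi}{d-1}\Big)I-\frac{\xi}{d-1}\,\hat x\otimes\hat x\Big].
\]
Since $\int(1-\cos k_1)(1-\hat k_1^2)|k|^{-d-\xi}dk\asymp1/\gamma$, we have $c_\gamma\asymp1$. Moreover
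\begin{equation}\label{eq:D}
0\le D\le D_0,\qquad |\nabla^2(D_0-D)|\le Cm^\gamma/\gamma,\qquad a(r)\ge c\min(r,1)^\xi .
\end{equation}
For the second bound, differentiate under the integral and split it at $|k|=m$. For the third, keep only the shell $1\le|k|\min(r,1)\le2$.

We use the following results of \cite{LR02,LR04}. The zero diffusivity dynamics is given by a measurable family of random Markov kernels $K_{s,t}(x,dz)$ with these properties:

\noindent-- $K_{s,t}$ depends only on the velocity in the time interval $[s,t]$. For fixed times and starting point, $K_{s,u}=K_{s,t}K_{t,u}$ almost surely. The law of the family is invariant under time shifts, translations and rotations.

\noindent-- Let particles $X_i$ move with these kernels, independently given $v$. After averaging over $v$, they form a Markov process and are continuous martingales, with $d\langle X_i,X_j\rangle=\mathcal C(X_i-X_j)\,dt$.

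\noindent-- Because $v$ is divergence free, two such particles are almost surely distinct at all times after their starting time, even if they start together.

We write $\E^v$ for the expectation given $v$, and $\F_t$ for the $\sigma$-field of the velocity on $[0,t]$. The separation $R$ of two particles has generator $D:\nabla^2$, which acts on radial functions as $r^{1-d}\partial_r\,r^{d-1}a(r)\,\partial_r$.

\begin{lem}\label{lem:pair}
Let $y_t:=|R_t|^\gamma$. Then
\begin{equation}\label{eq:y}
y_t=y_0+t+M_t+O\Big(m^\gamma\int_0^ty_u\,du\Big),
\end{equation}
where $M$ is the martingale $dM=\gamma y\,R\cdot dR/|R|^2$, and $d\langle M\rangle\le\frac{2\gamma}{d}y\,dt$. For $k\ge2$,
\begin{equation}\label{eq:mom}
\big\|\sup_{u\le t}y_u\big\|_k\le C_k(y_0+t),\qquad\big\|\sup_{u\le t}|M_u|\big\|_k\le C_k\sqrt\gamma\,(y_0+t).
\end{equation}
If $y_0=0$ and $p\ge2$, then $\E|R_t|^p\le(B_pt)^{p/\gamma}$, with $B_p\ge1$ independent of $\gamma$ and $m$.
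\end{lem}

{\bf Proof:} We have $D_0:\nabla^2|x|^\gamma=1$ and $|\nabla^2|x|^\gamma|\le C\gamma|x|^{\gamma-2}$. By (\ref{eq:D}), the drift of $y$ is $1+O(m^\gamma y)$ and is also bounded by $C$. It\^o's formula gives (\ref{eq:y}); if $y_0=0$, apply it from a small positive time and let that time tend to $0$. After localization, the Burkholder--Davis--Gundy (BDG) inequality gives
\[
\|\sup y\|_k\le y_0+Ct+C_k(\gamma t\,\|\sup y\|_k)^{1/2},
\]
and (\ref{eq:mom}) follows. Finally take $k=p/\gamma$. The drift of $y^k$ is at most $k(C+k\gamma/d)y^{k-1}\le kB_p\,y^{k-1}$. By H\"older's inequality, $\|y_t\|_k$ grows at rate at most $B_p$. $\square$

\medskip
By Markov's inequality, if $m^\gamma t\le2\gamma$ then, outside an event of probability $O(\gamma^\infty)$,
\begin{equation}\label{eq:conc}
\sup_{u\le t}|y_u-y_0-u|\le\gamma^{2/5}(y_0+t).
\end{equation}

\subsection{The scalar}

The stationary scalar is the integral of the source along backward trajectories. The time-reversed velocity has the same law as $v$, so we let these trajectories run forward. Write $(\mu,\mu')_\chi:=\iint\chi(z-z')\mu(dz)\mu'(dz')$, a nonnegative quadratic form. Given $v$, the field $\theta$ is centered Gaussian with covariance $G_0$, where
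\[
G_s(x,x'):=\int_s^\infty\big(K_{s,t}(x,\cdot),K_{s,t}(x',\cdot)\big)_\chi\,dt .
\]
Put $V_s(x,x'):=G_s(x,x)+G_s(x',x')-2G_s(x,x')$, and write $V(r)$ for $V_0(x,x')$ when $|x-x'|=r$. With $g_p$ the $p$-th absolute moment of a standard Gaussian,
\begin{equation}\label{eq:Sp}
S_p(r)=g_p\,\E\,V(r)^{p/2}.
\end{equation}

Let $\bar\chi(r)$ be the average of $\chi$ over the ball of radius $r$. Then $|\bar\chi|\le\min(1,r^{-d})$ and $\bar\chi=1+O(r^2)$. If $d=2$, $\bar\chi$ vanishes for $r\ge1$. Define
\[
F(r):=\int_r^\infty\frac{\rho\,\bar\chi(\rho)}{a(\rho)\,d}\,d\rho,\qquad \Phi(r^\gamma):=F(r).
\]
Thus $D:\nabla^2F=-\chi$ and $\Phi'(r^\gamma)=-r^\xi\bar\chi(r)/(\gamma d\,a(r))$. From (\ref{eq:D}) we get $|F(r)|\le C/r$ for $r\ge1$, and
\begin{equation}\label{eq:Phi}
|\Phi|+|\Phi'|\le C/\gamma,\qquad
\Phi'(r^\gamma)=\begin{cases}-\bar\chi(r)(1+O(\gamma))&\text{if }r^\gamma\le4T_*,\\ -1+O(\gamma)&\text{if }r^\gamma\le T_*/2.\end{cases}
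\end{equation}

\begin{lem}\label{lem:G}
We have $\|G_s(x,x)\|_k\le C_k/\gamma$. If $y$ and $M$ refer to a pair started from $(x,x')$ at time $s\ge0$, then for $t\ge s$
\begin{equation}\label{eq:Gmart}
\E[G_s(x,x')\,|\,\F_t]=F(|x-x'|)+\E^v\int_s^t\Phi'(y)\,dM .
\end{equation}
In particular $\E V(r)=2r^\gamma(1+O(\gamma))$ for $r^\gamma\le T_*/2$.
\end{lem}

{\bf Proof:} It\^o's formula gives
\[
\int_s^t\chi(R_u)\,du+F(|R_t|)=F(|x-x'|)+\int_s^t\Phi'(y)\,dM .
\]
The one-dimensional diffusion $|R|$ has speed measure $r^{d-1}dr$, which has infinite mass at infinity. So $|R_t|\to\infty$ in probability and $\E F(|R_t|)\to0$. By monotone convergence $\E G_s(x,x)=F(0)$. By Cauchy--Schwarz the integral $G_s(x,x')$ converges absolutely, and its mean is $F(|x-x'|)$.

By the flow property, the part of $G_s(x,x')$ coming from times after $t$ has conditional mean $\E^vF(|R_t|)$. This proves (\ref{eq:Gmart}). Since this conditional mean is at most $\sup|F|$, expanding the $k$-th power as a time-ordered integral gives $\E G_s(x,x)^k\le k!\,(\sup|F|)^k$. $\square$

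\section{An effective form of the spike rule}
\label{sec:spike}

Up to the factor $\lambda^2/2$, the generator of (\ref{eq:angle}) is
\[
\LL_\eta:=(\sin^2\phi+\eta)\,\partial_\phi^2+(d-2)\,\eta\cot\phi\,\partial_\phi .
\]
Its scale density and invariant density on $]0,\pi[$ are
\[
q_\eta'=\Big(1+\frac{\eta}{\sin^2\phi}\Big)^{(d-2)/2},\qquad\varpi_\eta=\frac{\sin^{d-2}\phi}{(\sin^2\phi+\eta)^{d/2}},
\]
in the sense that $\LL_\eta h=\varpi_\eta^{-1}(h'/q_\eta')'$. The substitution $x=\cot\phi$ gives the total mass
\[
Z_\eta:=\int_0^\pi\varpi_\eta=J_d\,\eta^{-1/2}(1+\eta)^{-(d-1)/2}.
\]
Let $w(\eta):=Z_\eta^{-1}\int_0^\pi\varpi_\eta\sin^2\phi\,d\phi$. The integrand is at most $1$ and tends to $1$ as $\eta\to0$. Hence $w(\eta)\le C\sqrt\eta$ for $\eta\le1$, and
\begin{equation}\label{eq:w}
w(\eta)\sim\pi\sqrt\eta/J_d\qquad(\eta\to0).
\end{equation}

In the picture of \cite{BB}, $\phi$ is nearly a reflected Brownian motion in the effective time $\lambda^2\int\sin^2\phi\,dt$, and its local time at the endpoints is proportional to $\lambda^2t/Z_\eta$. Our angle is not a Markov process, so we need this relation in a form that tolerates perturbations. We obtain it from the following function, which is a smoothed version of $\phi(\phi-\pi)/2$.

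\begin{lem}\label{lem:h}
For $0<\eta\le1$ there is a smooth function $h$ on $[0,\pi]$, even about both endpoints, such that
\[
\LL_\eta h=\sin^2\phi-w(\eta),\qquad|h'|\le C,\qquad|h''|+\frac{|h'|}{\sin\phi}\le\frac{C}{\sqrt\eta}.
\]
\end{lem}

{\bf Proof:} Define $h'(\phi):=q_\eta'(\phi)\int_0^\phi(\sin^2\psi-w(\eta))\,\varpi_\eta(\psi)\,d\psi$. This solves the equation, and is odd and analytic near $0$. The integral over $[0,\pi]$ vanishes, so $h$ is symmetric about $\pi/2$ and we may assume $\phi\le\pi/2$.

If $\sin^2\phi\ge\eta$, both $q_\eta'$ and the integral are bounded. If $\sin^2\phi\le\eta$, then $q_\eta'\le C\eta^{(d-2)/2}\phi^{2-d}$ and the integrand is at most $C\eta^{(1-d)/2}\psi^{d-2}$ in absolute value. So $|h'|\le C\phi/\sqrt\eta$. This proves the bounds on $h'$, and the bound on $h''$ follows from the equation. $\square$

\medskip
Now take two pairs of particles $A=(x_1,x_2)$ and $B=(x_3,x_4)$, which may share a particle. Let $R=x_1-x_2$ and $R'=x_3-x_4$, and let $\phi\in[0,\pi]$ be the angle between them. Put
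\begin{equation}\label{eq:eta}
Y:=\max_{i,j}|x_i-x_j|^\gamma,\qquad\eta_t:=\frac{d+1}{2d}\Big(\frac{Y-y_A}{y_A}+\frac{Y-y_B}{y_B}\Big).
\end{equation}
With $\beta:=\frac{d+1}{d-1}$, introduce the matrix-valued bilinear form
\[
Q(x,x'):=\beta\,(x\cdot x')\,I-\frac{x\otimes x'+x'\otimes x}{d-1}.
\]
It is the covariance of an isotropic incompressible linear flow.

\begin{lem}\label{lem:cov}
We have
\[
\frac{d\langle R,R'\rangle}{dt}=\frac{2}{\gamma dY}\Big[Q(R,R')+O\big((\gamma+m^\gamma Y)\,|R|\,|R'|\big)\Big].
\]
\end{lem}

{\bf Proof:} With $x_{ij}=x_i-x_j$, the left side equals
\[
D(x_{14})+D(x_{23})-D(x_{13})-D(x_{24})=\int_0^1\!\!\int_0^1\nabla^2D(x_{24}+uR-u'R')[R,R']\,du\,du'.
\]
By (\ref{eq:D}), replacing $D$ by $D_0$ produces the error term containing $m$. By homogeneity we may then assume that the four points have diameter $1$. On the unit ball, the Hessian of $\gamma d\,D_0(x)-Q(x,x)$ is bounded by
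\[
C\gamma|x|^{-\gamma}(1+\log(1/|x|))\le C\gamma|x|^{-1/2}.
\]
It remains to see that $\iint|x_{24}+uR-u'R'|^{-1/2}du\,du'\le C$. If one of $R,R'$ has length at least $1/4$, integrate first along that vector. Otherwise $|x_{24}+uR-u'R'|\ge1/2$ throughout. $\square$

\begin{lem}\label{lem:spike}
Let $m^\gamma b\le\gamma$. Let $\mathcal I\subset[b,2b]$ be an interval bounded by stopping times, on which $y_A,y_B,Y\in[b/2,4b]$. Then on $\mathcal I$
\begin{equation}\label{eq:bracket}
d\langle M_A-M_B\rangle=\frac{4\gamma}{d-1}\,y_Ay_B\,\big(\sin^2\phi+O(\eta_t+\gamma)\big)\frac{dt}{Y}.
\end{equation}
Moreover, for every deterministic $\eta\in\,]0,1]$,
\begin{equation}\label{eq:effective}
\Big|\int_{\mathcal I}\big(\sin^2\phi-w(\eta)\big)\frac{dt}{Y}\Big|\le\frac{C}{\sqrt\eta}\int_{\mathcal I}\big(|\eta_t-\eta|+\gamma\big)\frac{dt}{Y}+\mathcal R,
\end{equation}
where $\|\mathcal R\|_2\le C\sqrt\gamma$.
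\end{lem}

{\bf Proof:} Let $n,n'$ be the directions of $R,R'$. Apply Lemma \ref{lem:cov} to $(A,A)$, $(B,B)$ and $(A,B)$. The increments $u=dR/|R|$ and $u'=dR'/|R'|$ have covariance $\frac{2\,dt}{\gamma dY}$ times
\begin{equation}\label{eq:blocks}
\begin{pmatrix}Q(n,n)&Q(n,n')\\Q(n,n')&Q(n',n')\end{pmatrix}
+\begin{pmatrix}\frac{Y-y_A}{y_A}Q(n,n)&0\\0&\frac{Y-y_B}{y_B}Q(n',n')\end{pmatrix}+O(\gamma).
\end{equation}
Since $dM_A=\gamma y_A\,n\cdot u$, $n\cdot Q(n,n)n=1$ and $n\cdot Q(n,n')n'=1-\frac{d}{d-1}\sin^2\phi$, this gives (\ref{eq:bracket}).

Next we find the drift of $h(\phi)$, which is a smooth function of $(R,R')$. By continuity it suffices to compute it for $0<\phi<\pi$. Choose coordinates in the plane of $n,n'$ with
\[
n=(1,0),\quad e=(0,1),\quad n'=(\cos\phi,\sin\phi),\quad e'=(-\sin\phi,\cos\phi).
\]
Let $u_\perp,u'_\perp$ be the components of $u,u'$ normal to this plane. To second order, the increment of $\phi$ is
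\[
e'\cdot u'-e\cdot u+(n\cdot u)(e\cdot u)-(n'\cdot u')(e'\cdot u')+\frac{\cos\phi\,(|u_\perp|^2+|u'_\perp|^2)-2u_\perp\cdot u'_\perp}{2\sin\phi}.
\]
Under the first matrix in (\ref{eq:blocks}), the quadratic terms have mean zero. Indeed $n\cdot Q(n,n)e=0$, and each normal component has variance $\beta$ and cross covariance $\beta\cos\phi$. The linear term has variance
\[
2\beta-2\,e\cdot Q(n,n')e'=\frac{2d}{d-1}\sin^2\phi .
\]
The second matrix in (\ref{eq:blocks}) moves $n$ and $n'$ independently. It contributes $\beta\big(\frac{Y-y_A}{y_A}+\frac{Y-y_B}{y_B}\big)$ times the spherical Laplacian $\partial_\phi^2+(d-2)\cot\phi\,\partial_\phi$. Finally, the Hessian of $h(\phi)$ at unit vectors is $O(|h''|+|h'|/\sin\phi)=O(\eta^{-1/2})$. Altogether
\[
dh(\phi)=\frac{2\,dt}{(d-1)\gamma Y}\Big[\LL_{\eta_t}h+O(\gamma\eta^{-1/2})\Big]+d\mathcal N,
\]
where $\mathcal N$ is a martingale with $d\langle\mathcal N\rangle\le C\,dt/(\gamma b)$.

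By Lemma \ref{lem:h}, $\LL_{\eta_t}h=\sin^2\phi-w(\eta)+O(\eta^{-1/2}|\eta_t-\eta|)$. Integrate over $\mathcal I$ and multiply by $(d-1)\gamma/2$. The increment of $h$ contributes $O(\gamma)$, and $\mathcal N$ contributes $O(\sqrt\gamma)$ in $L^2$. $\square$

\section{Strong noise limit for four particles}
\label{sec:four}

\begin{defi}
A cluster of width $s$ consists of four particles, started at time $0$ from fixed points at mutual distances at most $s^{1/\gamma}$. They are independent given $v$, except that each of the pairs $(1,2)$ and $(3,4)$ may be glued. A glued pair is a single particle until time $s$, and then splits into two independent ones. Put $z_{ij}:=-s$ for a glued pair and $z_{ij}:=y_{ij}(0)$ otherwise, and
\[
\delta:=2\max_{i<j}z_{ij}-z_{12}-z_{34}\ \in[0,4s].
\]
\end{defi}

Here $y_{ij}$ and $M_{ij}$ are the processes of Lemma \ref{lem:pair} for the pair $(i,j)$. For a glued pair they vanish until time $s$.

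\begin{prop}\label{prop:four}
Let $T\le T_*$ and fix $\vartheta\in[0,1[$. When $s/T\to0$ and $\gamma^{2/3}T/s\to0$, uniformly over clusters of width $s$,
\begin{equation}\label{eq:four1}
\big\|\sup_{t\le T}|M_{12}-M_{34}|\big\|_4\le C\gamma^{1/2}s^{1/4}T^{3/4},
\end{equation}
\begin{equation}\label{eq:four2}
\E\int_{\vartheta T}^Td\langle M_{12}-M_{34}\rangle=\kappa_d\,\gamma\sqrt\delta\int_{\vartheta T}^T\sqrt t\,dt+o\big(\gamma\sqrt s\,T^{3/2}\big).
\end{equation}
\end{prop}

{\bf Proof:} The scaling $(x,t,m)\mapsto(xT^{-1/\gamma},t/T,mT^{1/\gamma})$ reduces us to $T=1$ and $m^\gamma\le\gamma$. Note that $\gamma\le s^{3/2}$.

\underline{Localization.} By (\ref{eq:mom}), up to time $t_1:=s^{1/3}$ each $M_{ij}$ is $O(\gamma^{1/2}s^{1/3})$ in $L^4$. This is negligible in both statements. Let $\tau$ be the first time $t\ge t_1$ at which $|y_{ij}(t)/t-1|\ge\sqrt s$ for some pair, capped at $1$. Apply (\ref{eq:conc}) at each of the $O(\log(1/\gamma))$ dyadic scales between $t_1$ and $1$. This gives $\mathbb P(\tau<1)=O(\gamma^\infty)$. By (\ref{eq:mom}) and H\"older's inequality, it suffices to treat the processes stopped at $\tau$.

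Let $\Xi$ be the maximum, over any two pairs of the cluster, of $\sup_{t\le\tau}|M_{ij}-M_{kl}|$. Put $U:=\|\Xi\|_4<\infty$. By (\ref{eq:y}), for $t_1\le t<\tau$,
\begin{equation}\label{eq:diff}
y_{ij}-y_{kl}=z_{ij}-z_{kl}+O(\Xi+\gamma).
\end{equation}

\underline{The upper bound.} Take any two pairs $A,B$, and let $\mathcal I=[b,2b]\cap[t_1,\tau]$ with $t_1\le b\le1$. By (\ref{eq:diff}), $\eta_t\le C(s+\Xi)/b$ on $\mathcal I$. Using (\ref{eq:effective}) with $\eta=s/b$, and then (\ref{eq:bracket}), we get
\[
\Big\|\int_{\mathcal I}\sin^2\phi\,\frac{dt}{Y}\Big\|_2\le C\sqrt{\frac sb}\Big(1+\frac Us\Big),
\]
\begin{equation}\label{eq:dyadic}
\Big\|\int_{\mathcal I}d\langle M_A-M_B\rangle\Big\|_2\le C\gamma\sqrt s\,b^{3/2}\Big(1+\frac Us\Big).
\end{equation}
Summing over dyadic $b$ and applying the BDG inequality gives $U^2\le C\gamma\sqrt s\,(1+U/s)$. Hence
\[
U\le C\gamma^{1/2}s^{1/4}+C\gamma s^{-1/2}\le C'\gamma^{1/2}s^{1/4}.
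\]
This proves (\ref{eq:four1}). It also shows that $U/s\le C'(\gamma^{2/3}/s)^{3/4}\to0$.

\underline{The asymptotics.} By (\ref{eq:dyadic}), the times before a small $\vartheta'>0$ contribute at most $C\gamma\sqrt s\,\vartheta'^{3/2}+o(\gamma\sqrt s)$. So we may assume $\vartheta>0$. Take $A=(1,2)$ and $B=(3,4)$. By (\ref{eq:eta}) and (\ref{eq:diff}), for $\vartheta\le t<\tau$,
\[
\eta_t=\frac{d+1}{2d}\,\frac{\delta+O(\Xi+\gamma)}{t}\,\big(1+O(\sqrt s)\big).
\]
Fix a small $\varepsilon>0$ and cut $[\vartheta,1]$ into finitely many intervals $[b,b']$ with $b'\le(1+\varepsilon^2)b$. On such an interval, stopped at $\tau$, use (\ref{eq:effective}) with
\[
\eta=\frac{d+1}{2d}\,\frac{\delta+\varepsilon^2s}{b}.
\]
Then $\eta\ge c\,\varepsilon^2s$ and $\E[|\eta_t-\eta|\mathbf 1_{t<\tau}]\le C_\vartheta\varepsilon^2s+o(s)$. The right side of (\ref{eq:effective}) therefore has mean at most $C_\vartheta\varepsilon\sqrt s\,(b'-b)+o(\sqrt s)$. By (\ref{eq:w}),
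\[
\E\int_{b\wedge\tau}^{b'\wedge\tau}\sin^2\phi\,\frac{dt}{Y}
=\Big[\frac{\pi}{J_d}\sqrt{\frac{d+1}{2d}}\,\frac{\sqrt\delta}{b^{3/2}}+O_\vartheta(\varepsilon\sqrt s)\Big](b'-b)+o(\sqrt s).
\]
In (\ref{eq:bracket}) we have $y_Ay_B=b^2(1+O(\varepsilon^2+\sqrt s))$, and the term $O(\eta_t+\gamma)$ contributes $O_\vartheta(\gamma s)$ in mean. Summing over the intervals and letting $\varepsilon\to0$ gives (\ref{eq:four2}), with the constant (\ref{eq:kappa}). $\square$

\medskip
We use Proposition \ref{prop:four} through a polarization identity. Let $W_i$ be square integrable functionals of pairs of particles, and let $W_i'$ be copies that are independent of them given $v$. If $\sum_ic_i=0$, then
\begin{equation}\label{eq:polar}
\E\Big(\sum_ic_i\,\E^vW_i\Big)^2=\sum_{i,j}c_ic_j\,\E[W_iW_j']=-\frac12\sum_{i,j}c_ic_j\,\E(W_i-W_j')^2 .
\end{equation}

\section{Batchelor limit for the scalar}
\label{sec:scalar}

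\subsection{The crossover via variances}

{\bf Proof of Proposition \ref{prop:cross}:} Put $s=r^\gamma$ and let $|x-x'|=r$. Take $x_1,x_2\in\{x,x'\}$, and let $y,M$ refer to a pair started from $(x_1,x_2)$. We claim that
\begin{equation}\label{eq:claim}
\big\|G_0(x_1,x_2)-\E G_0(x_1,x_2)+\E^vM_1\big\|_2^2=o(\gamma\sqrt s).
\end{equation}

First consider the part of $G_0(x,x)$ coming from times after $2$. It is nonnegative, with $L^3$ norm at most $C/\gamma$. Its mean is $\E F(|R_2|)$, which is $O(\gamma^\infty)$ by (\ref{eq:conc}) and the bounds on $F$. So its $L^2$ norm is $O(\gamma^\infty)$. By Cauchy--Schwarz the same holds for the corresponding part of $G_0(x_1,x_2)$. We may therefore replace $G_0(x_1,x_2)$ by its conditional expectation given $\F_2$.

By (\ref{eq:Gmart}) and Jensen's inequality, it remains to bound
\[
C\gamma\,\E\int_0^2\big(\Phi'(y_t)+\mathbf 1_{t\le1}\big)^2\,y_t\,dt .
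\]
Outside an event of probability $O(\gamma^\infty)$, we have $|y_t-t|\le\rho:=s+3\gamma^{2/5}$ for all $t\le2$. If $|t-1|\ge2\rho$, then $\log|R_t|$ has the sign of $t-1$ and absolute value at least $c\gamma^{-3/5}$. By (\ref{eq:Phi}), $\Phi'(y_t)+\mathbf 1_{t\le1}$ is then $O(\gamma)$. At the remaining times it is $O(1)$. The expression is thus at most $C\gamma\rho\le C'\gamma s^{3/5}$, which proves (\ref{eq:claim}).

Now $V(r)$ combines the pairs started from $(x,x)$, $(x',x')$ and $(x,x')$, with coefficients $1,1,-2$. Two copies of the same pair form a cluster with $\delta=0$. The first two pairs give $\delta=2s$, and either of them with the third gives $\delta=s$. By (\ref{eq:claim}), (\ref{eq:polar}) and (\ref{eq:four2}) with $T=1$ and $\vartheta=0$,
\[
\mathrm{Var}\,V(r)\sim\tfrac23\,\kappa_d\,\gamma\,\big(4\sqrt s-\sqrt{2s}\big).
\]
Finally $S_4/3S_2^2-1=\mathrm{Var}\,V/(\E V)^2$ and $\E V\sim2s$. $\square$

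\subsection{The exponents via entropy}
\label{sec:entropy}

Proposition \ref{prop:four} describes a cluster only while its width exceeds $\gamma^{2/3}$ times its age. To reach arbitrarily small $r$, we use a positive quantity that is additive along trajectories. For $0\le s\le s'$ define
\[
\Delta_{s,s'}(x):=s'-s+\int K_{s,s'}(x,dz)\,G_{s'}(z,z)-G_s(x,x).
\]
This is the scalar variance dissipated along the trajectories from $x$ during $[s,s']$. Its mean is $s'-s$, and it has all moments. By the flow property,
\begin{equation}\label{eq:Delta}
\begin{split}
\Delta_{s,s'}(x)={}&\int_s^{s'}\big[1-(K_{s,t}(x,\cdot),K_{s,t}(x,\cdot))_\chi\big]\,dt\\
&+\frac12\iint K_{s,s'}(x,dz)\,K_{s,s'}(x,dz')\,V_{s'}(z,z').
\end{split}
\end{equation}
The first term lies in $[0,s'-s]$, so $\Delta\ge0$. Telescoping the definition gives, for every integer $k\ge1$,
\begin{equation}\label{eq:add}
\Delta_{0,k\sigma}(0)=\sum_{j=0}^{k-1}\int K_{0,j\sigma}(0,dz)\,\Delta_{j\sigma,(j+1)\sigma}(z).
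\end{equation}
Introduce the nonnegative martingale of mean one and its entropy,
\[
N^s_t:=\frac1s\,\E[\Delta_{0,s}(0)\,|\,\F_t],\qquad H_s(t):=\E[N^s_t\log N^s_t].
\]
The function $H_s$ is nondecreasing, with $H_s(0)=0$.

\begin{lem}\label{lem:mono}
If $s=k\sigma$ and $s\le t\le t'$, then $H_s(t')-H_s(t)\le H_\sigma(t')-H_\sigma(t-s)$.
\end{lem}

{\bf Proof:} The function $\Psi(u,u'):=u'\log(u'/u)-u'+u$ is nonnegative and jointly convex. By the martingale property, $H_s(t')-H_s(t)=\E\Psi(N^s_t,N^s_{t'})$.

By (\ref{eq:add}), $N^s_t$ and $N^s_{t'}$ are averages, with the same weights $k^{-1}K_{0,j\sigma}(0,dz)$, of the martingales $\sigma^{-1}\E[\Delta_{j\sigma,(j+1)\sigma}(z)|\F_\cdot]$ at times $t$ and $t'$. Each of these martingales is independent of $\F_{j\sigma}$, hence of its weight, and has the law of $N^\sigma$ delayed by $j\sigma$. Jensen's inequality gives
\[
H_s(t')-H_s(t)\le\frac1k\sum_{j=0}^{k-1}\big[H_\sigma(t'-j\sigma)-H_\sigma(t-j\sigma)\big].
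\]
We conclude by the monotonicity of $H_\sigma$. $\square$

\medskip
So in each window of time a short stretch of trajectory gains at least as much entropy as a long one. We may then choose, window by window, a length to which Proposition \ref{prop:four} applies.

\begin{lem}\label{lem:window}
There are $\Lambda\ge1$ and $c_0>0$, depending only on $d$, with the following property. If $\gamma$ is small enough, $T\le T_*/4$ and $\Lambda\le s/(\gamma^{2/3}T)\le2\Lambda$, then
\[
H_s(T)-H_s(T/2)\ge c_0 .
\]
\end{lem}

{\bf Proof:} Let $A$ be a pair started at the origin at time $0$. Let $B$ be a glued pair started there, which splits at time $s$. By (\ref{eq:Gmart}),
\[
s\,(N^s_T-N^s_{T/2})=\E^v\int_{T/2}^T\Phi'(y_B)\,dM_B-\E^v\int_{T/2}^T\Phi'(y_A)\,dM_A .
\]
By (\ref{eq:conc}), $y_A$ and $y_B$ stay below $T_*/2$ outside an event of probability $O(\gamma^\infty)$. By (\ref{eq:Phi}), (\ref{eq:mom}) and the BDG inequality, replacing $\Phi'$ by $-1$ causes an error $O(\gamma T)$ in $L^4$. After this replacement the right side becomes
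\[
X:=\E^vW_A-\E^vW_B,\qquad W:=M_T-M_{T/2}.
\]

Put $\omega:=\gamma^{1/2}s^{1/4}T^{3/4}\ge\gamma^{2/3}T$. By (\ref{eq:four1}), $\|X\|_4\le C\omega$. Next apply (\ref{eq:polar}). The clusters $(A,A')$, $(A,B')$ and $(B,B')$ have $\delta=0$, $s$ and $2s$ respectively. By (\ref{eq:four2}),
\begin{equation}\label{eq:sqrt2}
\E X^2=\frac{2-\sqrt2}{2}\,\kappa_d\,\gamma\sqrt s\int_{T/2}^T\sqrt t\,dt+o(\omega^2).
\end{equation}
Fix $\Lambda$ large, and then take $\gamma$ small, so that $\E X^2\ge c\,\omega^2$. H\"older's inequality gives $\E|X|\ge\|X\|_2^3/\|X\|_4^2\ge c'\omega$. The error $O(\gamma T)$ is negligible compared with $\omega$, so
\[
\E|N^s_T-N^s_{T/2}|\ge\frac{c'\omega}{2s}\ge\frac{c'}{2}(2\Lambda)^{-3/4}.
\]
Finally, $H_s(T)-H_s(T/2)$ is the relative entropy of $N^s_T\,\mathbb P$ with respect to $N^s_{T/2}\,\mathbb P$. By Pinsker's inequality it is at least $\frac12(\E|N^s_T-N^s_{T/2}|)^2$. $\square$

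\medskip
{\bf Proof of Proposition \ref{prop:main}:} Let $\nu=p/2$ and $\sigma:=r^\gamma/B_p$, with $B_p$ from Lemma \ref{lem:pair}. We may assume $2\Lambda\gamma^{2/3}\le1/4$.

Let $T=4^{-i}T_*$ with $i\ge1$, and suppose $\sigma\le\gamma^{2/3}T$. Some multiple $s$ of $\sigma$ lies between $\Lambda\gamma^{2/3}T$ and $2\Lambda\gamma^{2/3}T$, and $s\le T/4$. Lemmas \ref{lem:mono} and \ref{lem:window} give $H_\sigma(T)-H_\sigma(T/4)\ge c_0$. Summing over all such $i$, with $\alpha:=c_0/\log4$,
\[
H_\sigma(T_*)\ge\alpha\log(\gamma^{2/3}T_*/r^\gamma)-c_0 .
\]
Write $N=N^\sigma_{T_*}$. Jensen's inequality under the probability $N\,\mathbb P$ gives $\E N^\nu\ge e^{(\nu-1)H_\sigma(T_*)}$. Therefore
\begin{equation}\label{eq:lower}
\E\,\Delta_{0,\sigma}(0)^\nu\ge\sigma^\nu\,\E N^\nu\ge c_p\,r^{\gamma\nu}\big(\gamma^{2/3}T_*/r^\gamma\big)^{\alpha(\nu-1)}.
\end{equation}

It remains to compare $\Delta$ with $V(r)$. The function $V_0^{1/2}$ satisfies the triangle inequality. Since $d\ge2$, a vector of length $\rho$ is a sum of at most $2+\rho/r$ vectors of length $r$. By homogeneity and isotropy,
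\[
\|V(\rho)\|_\nu\le(2+\rho/r)^2\,\|V(r)\|_\nu .
\]
In (\ref{eq:Delta}), $V_\sigma$ is independent of $K_{0,\sigma}$. Let $R$ be the separation of a pair started together. Our choice of $\sigma$ gives $\E|R_\sigma|^p\le r^p$, so by Jensen's inequality
\[
\|\Delta_{0,\sigma}(0)\|_\nu\le\sigma+\tfrac12\big\|2+|R_\sigma|/r\big\|_p^2\,\|V(r)\|_\nu\le\sigma+\tfrac92\|V(r)\|_\nu\le6\,\|V(r)\|_\nu .
\]
The last step uses $\sigma\le r^\gamma\le\E V(r)$. Combining this with (\ref{eq:lower}), (\ref{eq:Sp}) and $S_2(r)\le3r^\gamma$ proves the proposition. $\square$

\medskip
{\bf Proof of Corollary \ref{cor:main}:} The upper bound on $\zeta_p$ follows by letting $r\to0$ in Proposition \ref{prop:main}. For the lower bound, $V(r)\le2G_0(x,x)+2G_0(x',x')$ has all its moments bounded uniformly in $r$, by Lemma \ref{lem:G}. For $0<\varepsilon<1$, H\"older's inequality gives
\[
\E V^\nu\le(\E V)^{1-\varepsilon}\big(\E V^{1+(\nu-1)/\varepsilon}\big)^\varepsilon .
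\]
Hence $\zeta_p\ge(1-\varepsilon)\gamma$ for every such $\varepsilon$. $\square$

\section{Discussion}
\label{sec:disc}

We have shown that the relative anomaly of the Kraichnan scalar stays bounded away from zero in the Batchelor limit. The spikes enter through the factor $2-\sqrt2$ in (\ref{eq:sqrt2}). If the variance in Proposition \ref{prop:four} were linear in $\delta$, as it would be without the spikes, this factor would vanish. The square root is the order of the inverse mass $1/Z_\eta$ of the invariant measure.

Propositions \ref{prop:main} and \ref{prop:cross} also show why the effect is hard to observe. For $T_*=1$, the flatness departs from $3$ only around $r\approx\gamma^{2/(3\gamma)}$, which is about $2\times10^{-7}$ for $\xi=1.9$. This suggests that a simulation covering a few decades at such values of $\xi$ measures a transient slope, and not the exponent.

Our method gives neither the value of $\alpha$ nor the existence of a limit. The distances $y_{ij}$ are ultrametric up to a factor $2^\gamma$, so a cloud of particles is nearly a tree, and $\delta$ is the distance between two of its nodes. Proposition \ref{prop:four} suggests that this tree, magnified by $\gamma^{-2/3}$, converges to a diffusion in which $d$ only sets the unit of time. This leads to:

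\begin{conj}
For each $p>2$, the ratio $\zeta_p/\zeta_2$ has a limit as $\xi\to2$, and this limit does not depend on $d$, $m$ or $\chi$.
\end{conj}

Two further questions remain:

\noindent-- Is $\zeta_4/\zeta_2$ bounded away from $1$ as $\xi\to2$? Corollary \ref{cor:main} does not exclude saturation at low order, as observed in \cite{CLMV}.

\noindent-- Does the mechanism survive when the velocity is correlated in time? The angle would still be attracted to $0$, but the spike rate might then be a different power of $\eta$.

\end{document}
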